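# Incompressible shocks: energy dissipation for the Euler equations in the Onsager-critical space $B^{1/3}_{3,\infty}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct bounded weak solutions of the unforced incompressible Euler equations on $\mathbb T^d$, $d\ge2$, that belong to $L^\infty_tB^{1/3}_{3,\infty}$, satisfy the local energy inequality, and have strictly decreasing energy. This settles the endpoint case of Onsager's conjecture on the $L^3$ scale. The dissipation is concentrated on moving hyperplanes, as for a shock wave. The solutions are built from an exact steady flow with infinitely many rows of vortices, which we obtain from a single fixed point argument.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For a bounded distributional solution of
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0,\tag{1.1}$$
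the energy defect of Duchon and Robert [12] is
$$\mathcal D=-\partial_t\tfrac12|u|^2-\operatorname{div}\big((\tfrac12|u|^2+p)u\big).$$
The *local energy inequality* is the condition $\mathcal D\ge0$. For $0<s<1$, the space $B^s_{q,\infty}$ consists of the $f\in L^q$ with $\|f(\cdot+h)-f\|_{L^q}=O(|h|^s)$. Replacing $O$ by $o$ gives $B^s_{q,c_0}$.

### Previous results

**Conservation.** After work of Eyink [13] and Constantin, E and Titi [6], Cheskidov, Constantin, Friedlander and Shvydkoy [4] proved energy conservation in $L^3_tB^{1/3}_{3,c_0}$. Fjordholm and Wiedemann [14] gave an averaged ("VMO") form of this condition. Bardos, Gwiazda, Świerczewska-Gwiazda, Titi and Wiedemann [1] extended it to general conservation laws in bounded domains.

As noted in [1], shocks show that for genuinely nonlinear hyperbolic systems the condition cannot be relaxed to $B^{1/3}_{3,\infty}$. For (1.1) it was known only to be *almost* necessary. The critical vector fields with nonzero energy flux in [4, 13] are not constructed as solutions.

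**Dissipation below the endpoint.** Building on the convex integration method of De Lellis and Székelyhidi [8], Isett [17] constructed non-conservative solutions in $C^\beta$ for every $\beta<1/3$. See also [3], [16] for $d=2$, and [19] for intermittent solutions. The closest approach to the endpoint is Isett's modulus of continuity [18]
$$|h|^{\frac13-C\sqrt{\log\log|h|^{-1}/\log|h|^{-1}}}.$$
With the local energy inequality, the best results are $C^\beta$ for $\beta<1/7$ (De Lellis and Kwon [7]) and $C_t(B^\beta_{3,\infty}\cap L^{1/(1-3\beta)})$ for $\beta<1/3$ (Giri, Kwon and Novack [15]). Borderline examples are known when an external force is allowed [5].

**Rigidity at the endpoint.** The obvious analogues of shocks do not dissipate. Energy is conserved by regular vortex sheets (Shvydkoy [20]) and by all solutions in $L^\infty\cap L^1_tBV$ (De Rosa and Inversi [9]). De Rosa, Inversi and Nesi [10] showed that a defect measure cannot charge Lipschitz hypersurfaces if $u$ and $p$ are bounded and have strong one-sided traces. The critical case of Onsager's conjecture is recorded as open in [10, 11].

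### New results

**Theorem 1.** *Let $d\ge2$ and $\delta>0$. There is a bounded weak solution $(u,p)$ of (1.1) on $\mathbb T^d\times[0,1]$ with the following properties.*

1. *For every $1<q<\infty$, both $u$ and $p$ belong to $C_tL^q\cap L^\infty_tB^{1/q}_{q,\infty}$, and to $B^{1/q}_{q,\infty}$ in space-time. In particular $u\in L^\infty_tB^{1/3}_{3,\infty}$.*
2. *The defect $\mathcal D$ is a positive multiple of surface measure on two moving hyperplanes. In particular the local energy inequality holds.*
3. *The energy $E(t)=\frac12\int|u(t)|^2$ is affine and strictly decreasing, and $E(1)\le\delta E(0)$.*
4. *The solution is smooth outside a finite union $\Sigma$ of space-time hyperplanes, and $|\nabla_{x,t}(u,p)|\le C/\operatorname{dist}(\cdot,\Sigma)$.*

So the conservation theorems of [1, 4, 14] are sharp for (1.1): $o$ cannot be replaced by $O$. Theorem 1 also brings the result of [15] to the endpoint, with bounded velocity, and shows that the trace hypothesis in [10] cannot be dropped. The solutions satisfy $\|u(\cdot+h,t)-u(\cdot,t)\|_{L^1}\le C|h|\log(1/|h|)$ for small $h$, so the $BV$ hypothesis of [9] is sharp up to a logarithm.

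Our solutions are discontinuous, and for $d\ge 3$ they depend on only two space variables. We do not settle the endpoint question in the Hölder space $C^{1/3}$.

Theorem 1 follows from a result on steady planar flows. In a slab, the mass and momentum fluxes on the two faces can be prescribed arbitrarily, subject only to their global balance, while the energy flux is zero.

**Theorem 2.** *Let $U^\pm\in L^\infty(\mathbb T;\mathbb R)$ and $\tau^\pm\in L^\infty(\mathbb T;\mathbb C)$ satisfy $\int U^+=\int U^-$ and $\int\tau^+=\int\tau^-$. There is a smooth steady solution $(v,P)$ of (1.1) in $\mathbb T\times(-4,4)$ with*
$$|v|+|P|+(4-|y|)(|\nabla v|+|\nabla P|)\le C,$$
*and there are heights $y_n^*\to\pm4$ as $n\to\pm\infty$, such that on the lines $y=y_n^*$*
$$\tfrac12|v|^2+P=0,\qquad v_2\overset{*}{\rightharpoonup}U^\pm,\qquad (v_2^2+P)+iv_1v_2\overset{*}{\rightharpoonup}\tau^\pm .$$
*The limits are in $L^\infty(\mathbb T)$ as $n\to\pm\infty$.*

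The conservation theorems for bounded domains in [1, 2] assume that the normal energy flux vanishes at the wall. This does not follow from boundedness, interior regularity and impermeability.

**Corollary 3.** *There is a bounded solution of (1.1), smooth in the open channel $\mathbb T\times(-4,4)$, whose velocity has zero weak normal trace on both walls, while $(\frac12|u|^2+p)u_2$ has weak trace $1$ on both walls.*

### Idea of the proof

We place rows of small vortices of alternating sign on lines that accumulate geometrically at $y=\pm4$. Between the rows the flow is irrotational.

A row resists displacement like an elastic string. The force on its vortices is, to first order, a discrete second derivative of their displacement. The row can therefore absorb small forces except at the lowest frequencies. By Cauchy's theorem, the low-frequency force is the difference between the momentum fluxes in the two adjacent gaps. We prescribe these fluxes exactly, using the product of two harmonic waves emitted by the rows that bound each gap.

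Producing a low-frequency term from a product of waves is an idea of Nash, brought to fluids in [8]. Replacing point vortices by smooth cores is classical; see for instance [21]. The resulting energy loss is that of the Borda–Carnot formula in hydraulics. The proof is self-contained.

## 2. Proof of Theorem 1 and Corollary 3 from Theorem 2

Let $V(x)=\operatorname{sign}\sin x$. Define steady weak solutions outside the slab by
$$(v,P)=\big((0,V-1),\,-2\big)\quad(y>4),\qquad (v,P)=\big((0,-1),\,-1\big)\quad(y<-4).$$
Their fluxes are
$$U^+=V-1,\qquad U^-=-1,\qquad \tau^+=(V-1)^2-2=-2V,\qquad\tau^-=0 .$$
The means agree, so Theorem 2 fills in the slab. Integrate by parts between $y_{-n}^*$ and $y_n^*$ and let $n\to\infty$. The boundary terms cancel those from the outer regions, so $(v,P)$ is a steady weak solution on $\mathbb T\times\mathbb R$.

The energy flux $(\frac12|v|^2+P)v$ is divergence free in each of the three regions. Its vertical component vanishes on the lines $y=y_n^*$. It also vanishes for $y>4$, where $v_2\in\{0,-2\}$. For $y<-4$ it equals $\frac12$. Hence
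$$-\operatorname{div}\big((\tfrac12|v|^2+P)v\big)=\tfrac12\,\delta_{\{y=-4\}} .$$

Set $u=v(x,y-t)+(0,1)$ and $p=P(x,y-t)$. By Galilean invariance this solves (1.1) with $\mathcal D=\frac12\delta(y-t+4)$. Ahead of the slab it is the shear flow $(0,V)$ with $p=-2$. Behind the slab the fluid is at rest with $p=-1$.

Both states are invariant under the symmetry
$$(x,y,u_1,u_2)\mapsto(x+\pi,-y,u_1,-u_2).$$
Let $N$ be a large integer and let $5\le t\le\pi N-5$. Use $(u,p)$ for $0\le y\le\pi N$ and its image under the symmetry for $-\pi N\le y\le0$. The two agree near $y=0$ and near $y=\pm\pi N$. We obtain a weak solution that is $2\pi N$-periodic in $x$ and $y$.

Its energy per unit length in $x$ is $C_0+\pi N-t$, with $C_0$ independent of $N$. The ratio of final to initial energy therefore tends to $0$ as $N\to\infty$. Rescaling space and time gives properties 2–4 on $\mathbb T^2\times[0,1]$. For $d>2$, extend the solution trivially.

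Continuity in $L^q$ follows from continuity of translations. For the Besov bound, treat separately the points within distance $2|h|$ of the singular lines. Boundedness and property 4 give, uniformly in $t$,
$$\|u(\cdot+h,t)-u(\cdot,t)\|_{L^q}^q\le C|h|+C|h|^q\int_{|h|}^{2\pi}s^{-q}\,ds .$$
This is $O(|h|)$ for $q>1$, and $O(|h|\log(1/|h|))$ for $q=1$. The same argument applies to $p$ and to space-time increments. This proves Theorem 1. ∎

For Corollary 3, take $U^\pm=0$ and $\tau^\pm=i$ in Theorem 2, and set $u=v(x-t,y)+(1,0)$, $p=P(x-t,y)$. On the lines $y=y_n^*$ we have $u_2\rightharpoonup0$ and $(\frac12|u|^2+p)u_2=v_1v_2+\frac12v_2\rightharpoonup1$. ∎

### Notation

The rest of the paper proves Theorem 2. Write $z=x+iy$. For a real stream function $\psi$ put
$$v=(-\psi_y,\psi_x),\qquad w[\psi]=2\partial_z\psi=v_2+iv_1 .$$
We allow $\psi$ to be a periodic function plus a multiple of $x$. The function $w[\psi]$ is holomorphic where $\psi$ is harmonic. If
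$$\Delta\psi\,\nabla\psi=\nabla B,\tag{2.1}$$
then $v$ is a steady Euler flow with pressure $P=B-\frac12|v|^2$. Where $B=0$,
$$(v_2^2+P)+iv_1v_2=\tfrac12w[\psi]^2.\tag{2.2}$$

Constants $C,c$ are absolute unless they carry a subscript, and $\|\cdot\|$ is the supremum norm. Fix a real even $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$.

We use the following standard bound, both for functions on $\mathbb T$ and for sequences. A Fourier multiplier with Lipschitz symbol $M$, either supported in an interval of bounded length or $2\pi$-periodic, has norm at most $C(\|M\|+\|M'\|)$ on $L^\infty$. In the first case the same bound holds for every dilate of $M$.

## 3. Vortex cores

Let $\mathcal N\theta=\log|\cdot|*\theta$ on $\mathbb R^2$, so that $\Delta\mathcal N\theta=2\pi\theta$.

**Lemma 3.1.** *There is a constant $C_*$ with the following property. Let $\Theta$ be the set of real functions $\theta$ supported in $\{|\mathbf x|\le3/2\}$ with*
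$$\operatorname{Lip}\theta\le C_*,\qquad\int\theta=1,\qquad\int\mathbf x\,\theta=0 .$$
*For every real $\alpha$ that is small enough in $C^1(\{|\mathbf x|\le2\})$, there are $\theta=\theta[\alpha]\in\Theta$, $\beta\in\mathbb R^2$, and a smooth function $f_\alpha$ vanishing on $[0,\infty)$, such that*
$$\theta=f_\alpha(\Phi)\quad\text{on }\{|\mathbf x|\le2\},\qquad\text{where }\Phi=\mathcal N\theta+\alpha+\beta\cdot\mathbf x .$$
*Moreover $\Phi>0$ for $3/2\le|\mathbf x|\le2$. The map $\alpha\mapsto\theta[\alpha]$ is continuous in the supremum norm, and $\theta[\alpha]$ is smooth if $\alpha$ is.*

*Proof.* Choose a smooth radial $\theta_0$ of integral one that is positive for $r=|\mathbf x|<1$, zero for $r\ge1$, and constant near $0$. Then $\Phi_0=\mathcal N\theta_0$ satisfies $\Phi_0'(r)>0$ for $r>0$, and $\Phi_0=\log r$ for $r\ge1$. Thus $\theta_0=f(\Phi_0)$ for a smooth $f$ vanishing on $[0,\infty)$.

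Let $\mathcal L=\Delta-2\pi f'(\Phi_0)$, and let $q_0$ be the regular radial solution of $\mathcal Lq_0=0$ with $q_0(0)=1$. Choose $f_1\in C_c^\infty(-\infty,0)$ with $\int f_1(\Phi_0)q_0\ne0$. A narrow bump at $\Phi_0(0)$ will do.

We solve
$$\theta-(f+tf_1)(\mathcal N\theta+\alpha+\beta\cdot\mathbf x)=0,\qquad\int\theta=1,\qquad\int\mathbf x\,\theta=0$$
for $(\theta,t,\beta)\in C(\{r\le2\})\times\mathbb R\times\mathbb R^2$ near $(\theta_0,0,0)$ by the implicit function theorem. The linearization at $\alpha=0$ is a compact perturbation of the identity, so it suffices to show that it is injective.

Let $(\dot\theta,\dot t,\dot\beta)$ be in its kernel, and put $H=\mathcal N\dot\theta+\dot\beta\cdot\mathbf x$. Then $\dot\theta$ is supported in $r\le1$, and
$$\mathcal LH=2\pi\dot t\,f_1(\Phi_0)\ \text{ on }\mathbb R^2,\qquad H-\dot\beta\cdot\mathbf x=O(r^{-2})\ \text{ at infinity}.$$
Consider the angular Fourier modes $H_k(r)$.

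- The mode $H_0$ vanishes for $r\ge1$. Pairing its equation with $q_0$ gives $\dot t=0$. ODE uniqueness then gives $H_0=0$.
- The modes $H_{\pm1}$ are regular at $0$, so they are multiples of the solution $\Phi_0'$, which equals $1/r$ for $r\ge1$. They are also multiples of $r$ there. Hence they vanish, and $\dot\beta=0$.
- For $|k|\ge2$ write $H_k=\Phi_0'q$. Then $(r\Phi_0'^2q')'=(k^2-1)\Phi_0'^2q/r$. Multiply by $\bar q$ and integrate over $(0,\infty)$. The boundary terms vanish, so $q=0$.

Thus $H=0$ and $\dot\theta=0$, which proves injectivity.

For small $\alpha$, the function $\Phi$ is close to $\Phi_0$ in $C^1$. This gives its positivity for $r\ge3/2$, the support condition and the Lipschitz bound. Smoothness follows by elliptic bootstrapping. ∎

## 4. The field between the rows

Put
$$h_n=(3/4)^n\ \ (n\ge0),\qquad h_n=(4/5)^{|n|}\ \ (n<0),\qquad y_0=0,\qquad y_{n+1}=y_n+h_n .$$
Then $y_n\to\pm4$ as $n\to\pm\infty$. *Row $n$* is the line $y=y_n$. *Gap $n$* is the strip $y_n<y<y_{n+1}$, and its midline has height $y_n^*=y_n+h_n/2$.

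In formulas indexed by $n$, the superscript $\pm$ on the data and the sign in $\pm4$ mean $+$ for $n\ge0$ and $-$ for $n<0$. In gap $n$ we have $|y\mp4|\le5h_n$. Also,
$$(\nu_-,\nu_+):=\Big(\frac{h_n}{h_{n-1}},\frac{h_n}{h_{n+1}}\Big)\in\Big\{\big(\tfrac34,\tfrac43\big),\big(\tfrac54,\tfrac43\big),\big(\tfrac54,\tfrac45\big)\Big\}.\tag{4.1}$$

We will choose a large $\kappa$ and a small $\eta>0$, both independent of the data. By the scaling $(v,P)\mapsto(\lambda v,\lambda^2P)$ we may assume
$$\|U^\pm\|\le e^{-\kappa}\eta,\qquad\|\tau^\pm\|\le e^{-\kappa}\eta^2 .$$
Let $\bar U$ be the common mean of $U^\pm$, and let $\psi^\pm$ be the periodic mean-zero primitive of $U^\pm-\bar U$. Write $D_x=-i\partial_x$ and $Q_n=\chi_0(h_nD_x)$. Our target for $w^2$ in gap $n$ is
$$T_n(z)=2\sum_{\ell\in\mathbb Z}\chi_0(h_n\ell)\,\widehat{\tau^\pm}(\ell)\,e^{i\ell(z\mp4i)} .$$
By the multiplier bound, $|T_n|\le Ce^{-\kappa}\eta^2$ in gap $n$.

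Consider a periodic harmonic function in a strip of height $h$, with values $g_{\rm bot}$ and $g_{\rm top}$ on the two sides. Separation of variables shows that on the midline
$$w=h^{-1}\big(\mu(hD_x)g_{\rm bot}-\mu(-hD_x)g_{\rm top}\big),\qquad\mu(\xi)=\frac{i\xi e^{\xi/2}}{\sinh\xi}.\tag{4.2}$$

Let $\mathcal A_n$ be the set of complex trigonometric polynomials of degree at most $2/h_n$ and supremum norm at most $1$. Put $\ell_n=\lceil\kappa/h_n\rceil$. Given $a_n\in\mathcal A_n$ for all $n$, define
$$g_n=2h_n\operatorname{Re}\big[\mu(h_nD_x)^{-1}(a_ne^{i\ell_nx})\big],\qquad\tilde g_n=-2h_n\operatorname{Re}\big[\mu(h_n\ell_n)^{-1}e^{-i\ell_nx}\big].$$
Let $\Psi$ be continuous in the slab and harmonic in every gap, with $\Psi-\bar Ux$ periodic and
$$\Psi(x,y_n)=\bar Ux+Q_n\psi^\pm+\eta\,(g_n+\tilde g_{n-1}).$$
Then $\Delta\Psi=\sum_n\sigma_n(x)\,\delta(y-y_n)$, where $\sigma_n$ is the jump of $\Psi_y$ across row $n$.

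**Lemma 4.1.** *One can fix $\kappa$ and a constant $C_\kappa$ so that the following hold for all choices of $(a_n)$.*

*(i) In gap $n$ we have $|\nabla\Psi|\le C_\kappa\eta$ and $|\Psi-\bar Ux-\psi^\pm|\le C_\kappa\eta h_n$. The function $\sigma_n$ is a real trigonometric polynomial, and $|\sigma_n(x)|\le C_\kappa\eta$ for complex $x$ with $|\operatorname{Im}x|\le h_n$.*

*(ii) If $w_*$ is a function on the midline of gap $n$ with $|w_*-w[\Psi]|\le e^{-\kappa}\eta$, then*
$$\big\|Q_n\big[\eta^{-2}(w_*^2-T_n)-2a_n\big]\big\|\le2 .$$

*Proof.* (i) Suppose that the boundary values of a periodic harmonic function in a strip of height $h$ have degree at most $R/h$ and size at most $Mh$. Then its gradient is at most $C_RM$, by separation of variables and the multiplier bound.

Write $\Psi=\Psi^0+\eta\Psi^1$, where $\Psi^1$ has the boundary values $g_n+\tilde g_{n-1}$. The observation gives $|\nabla\Psi^1|\le C_\kappa$.

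In gap $n$, compare $\Psi^0$ with the harmonic function $\bar Ux+\cosh((y-y_n)D_x)Q_n\psi^\pm$, whose gradient is at most $Ce^{-\kappa}\eta$. Since $\|(1-Q_n)\psi^\pm\|\le Ch_ne^{-\kappa}\eta$, the difference has boundary values of size at most $Ch_ne^{-\kappa}\eta$ and degree at most $C/h_n$. This includes the gap $n=-1$, where the data switch, because $h_{-1}=4/5$. Hence
$$|\nabla\Psi^0|\le Ce^{-\kappa}\eta.\tag{4.3}$$
The first two bounds in (i) follow. The third follows because $\sigma_n$ has degree at most $C_\kappa/h_n$.

(ii) We have
$$|\mu|+|\mu'|\le C|\xi|e^{\xi/2-|\xi|}\quad(|\xi|\ge1),\qquad|1/\mu|+|(1/\mu)'|\le C\xi^{-1}e^{\xi/2}\quad(\xi\ge1).$$
Each of $g_n/h_n$ and $\tilde g_n/h_n$ is therefore a sum of two conjugate wave packets of size $O(\kappa^{-1}e^{\kappa/2})$. Their frequencies $\ell$ satisfy $|h_n\ell|=\kappa+O(1)$.

Apply (4.2) with $g_{\rm bot}=g_n+\tilde g_{n-1}$ and $g_{\rm top}=g_{n+1}+\tilde g_n$. Using (4.3) and $\nu_-,\nu_+\ge3/4$, we obtain
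$$\eta^{-1}w_*=a_ne^{i\ell_nx}+e^{-i\ell_nx}+f_-+f_++O(e^{-5\kappa/8}).$$
Here $f_-$ comes from the positive-frequency packet of $\tilde g_{n-1}$, and $f_+$ from the negative-frequency packet of $g_{n+1}$. Both are $O(e^{\kappa/8})$.

The four displayed packets have $h_n\ell$ within $O(1)$ of $\kappa$, $-\kappa$, $\nu_-\kappa$ and $-\nu_+\kappa$, respectively. By (4.1), every sum of two of these numbers, other than $\kappa-\kappa$, has modulus at least $\kappa/12$. For large $\kappa$, the operator $Q_n$ therefore annihilates every product of two packets except the product of the first two. That product contributes $2a_n$ to the square. The norm in (ii) is thus at most $Ce^{-\kappa/2}$, which is at most $2$ for large $\kappa$. ∎

With $\kappa$ now fixed, let $K$ be sufficiently large and set
$$\varepsilon=K^{-10},\qquad\rho=K^{-30},\qquad\eta=\varepsilon/(2C_\kappa).$$

## 5. The rows

### 5.1. The unknowns

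The vortices of row $n$ have spacing $L_n=\pi/\lceil\pi K/h_n\rceil$, so $K\le h_n/L_n\le K+1$. We use *row coordinates*
$$Z=X+iY=(z-iy_n)/L_n$$
and divide stream functions by $L_n$. This leaves $w$ and the densities of vortex sheets unchanged.

The period becomes the even integer $J=2\pi/L_n$. The strip $S_n$ between rows $n-1$ and $n+1$ becomes $-H_-<Y<H_+$, with $3K/4\le H_\pm\le2K$. Let $G$ be the inverse of $\Delta$ on the periodic strip $S_n$ with zero Dirichlet conditions. We omit the index $n$ when it is fixed.

For each $n$, the unknowns are:

- an amplitude $a_n\in\mathcal A_n$;
- a $J$-periodic function $s$, holomorphic in $|\operatorname{Im}X|<K/8$ and real on $\mathbb R$, with $|s|\le\varepsilon$;
- $J$-periodic sequences $b_j\in\mathbb R$, $\zeta_j\in\mathbb C$ and $\theta_j\in\Theta$, with
$$\|b\|\le K^{-5}\varepsilon,\qquad\|\zeta\|\le K^{1/2}\varepsilon.$$

Give $s$ the topology of locally uniform convergence and $\Theta$ that of uniform convergence. By the theorems of Montel, Arzelà–Ascoli and Tychonoff, the product $\mathcal X$ of these sets over all $n\in\mathbb Z$ is a nonempty compact convex subset of a locally convex space.

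Given a point of $\mathcal X$, define the vortex positions, strengths and vorticity of row $n$ by
$$Z_j=j+\zeta_j,\qquad\Gamma_j=(-1)^j(1+b_j)+\frac{s(j)}{2\pi},\qquad\omega_n=2\pi\sum_j\frac{\Gamma_j}{\rho^2}\,\theta_j\Big(\frac{Z-Z_j}\rho\Big).$$
Let $\varphi_n=G\big(\omega_n-s\,\delta(Y)\big)$, extended by zero outside $S_n$. Converting back to the original coordinates, define the locally finite sum
$$\psi=\Psi+\sum_n\varphi_n,\qquad w=w[\psi].$$
It satisfies
$$\Delta\psi=\sum_n\omega_n+\sum_n(s_n^{\rm new}-s_n)\,\delta(y-y_n),\tag{5.1}$$
where
$$s_n^{\rm new}=\sigma_n+\partial_y\varphi_{n+1}(\cdot,y_n+)-\partial_y\varphi_{n-1}(\cdot,y_n-).\tag{5.2}$$

### 5.2. The field far from a row

For a periodic measure $\nu$ we have $w[G\nu](Z)=\frac1{2\pi}\int\mathcal K(Z,Z')\,d\nu(Z')$, where the integral is over the unrolled strip and
$$\mathcal K(Z,Z')=\gamma\coth\gamma(Z-Z')-\gamma\coth\gamma(Z-\overline{Z'}+2iH_-),\qquad\gamma=\frac{\pi}{2(H_++H_-)}.$$
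Put $R(Z,Z')=\mathcal K(Z,Z')-(Z-Z')^{-1}$, $\mathcal K_0=\mathcal K(\cdot,0)$ and $R_0=R(\cdot,0)$. The kernels $\mathcal K$ and $R$ are invariant under simultaneous real translations of $Z$ and $Z'$.

For $-H_--K/8\le\operatorname{Im}Z\le H_++K/8$ and $|\operatorname{Im}Z'|\le1$, the function $R$ is holomorphic in $Z$. Scaling by $K$ shows that there, for $k=0,1,2$,
$$|\nabla^k\mathcal K|\le C\frac{e^{-c|Z-Z'|/K}}{|Z-Z'|^{1+k}},\qquad|\nabla^kR|\le\frac{C}{(K+|Z-Z'|)^{1+k}}.\tag{5.3}$$

We also use a consequence of Poisson summation. Suppose $g$ is holomorphic and $O(|X|^{-2})$ at infinity on $|\operatorname{Im}X|\le K/10$, with $L^1$ norm at most $C$ on each horizontal line. Then $|\hat g(\xi)|\le Ce^{-K|\xi|/10}$, and so
$$\Big|\sum_lg(l)-\int_{\mathbb R}g\Big|+\Big|\sum_l(-1)^lg(l)\Big|\le Ce^{-cK}.\tag{5.4}$$

**Lemma 5.1.** *On the part of $\overline{S_n}$ where $|Y|\ge K/4$, we have $|w[\varphi_n]|\le CK^{-1/2}\varepsilon$.*

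*Proof.* Identifying $\mathbb R^2$ with $\mathbb C$, we have
$$w[\varphi_n](Z)=\sum_l\Gamma_l\int\mathcal K(Z,Z_l+\rho\mathbf x)\theta_l(\mathbf x)\,d\mathbf x-\frac1{2\pi}\int_{\mathbb R}\mathcal K_0(Z-X')s(X')\,dX' .$$
By (5.3), replacing $Z_l+\rho\mathbf x$ by $l$ and dropping $b_l$ costs at most $C(\|\zeta\|+\rho)/K+C\|b\|\le CK^{-1/2}\varepsilon$. What remains is
$$\sum_l(-1)^l\mathcal K_0(Z-l)+\frac1{2\pi}\Big(\sum_l\mathcal K_0(Z-l)s(l)-\int\mathcal K_0(Z-X')s(X')\,dX'\Big).$$
This is $O(e^{-cK})$ by (5.4). ∎

The lemma has three consequences.

**(a) The new amplitude.** On the midline of gap $n$ we have $\psi-\Psi=\varphi_n+\varphi_{n+1}$. Hence $|w-w[\Psi]|\le CK^{-1/2}\varepsilon\le e^{-\kappa}\eta$ there, for large $K$. By Lemma 4.1(ii),
$$a_n^{\rm new}:=-\tfrac12Q_n\big[\eta^{-2}(w^2-T_n)|_{y=y_n^*}-2a_n\big]\in\mathcal A_n.\tag{5.5}$$

**(b) The new sheet.** Since $L_{n\pm1}\ge L_n/2$, the lemma applied to rows $n\pm1$ gives $|\nabla\varphi_{n\pm1}|\le CK^{-1/2}\varepsilon$ for $|Y|\le K/4$, in the coordinates of row $n$. By Schwarz reflection, the normal derivatives in (5.2) extend holomorphically to $|\operatorname{Im}X|<K/4$ with the same bound. There $|\sigma_n|\le\varepsilon/2$. So $s_n^{\rm new}$ satisfies all the conditions imposed on $s_n$.

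**(c) The ambient field.** The function
$$A=\Psi+\varphi_{n-1}+\varphi_{n+1}-G\big(s^{\rm new}\delta(Y)\big)$$
is harmonic in $S_n$, and
$$|w[A]|\le C\varepsilon\qquad\text{for }|Y|\le K/4.\tag{5.6}$$
The first three terms have already been estimated. For the last, shift the contour in $\int\mathcal K_0(Z-X')s^{\rm new}(X')\,dX'$ by $K/10$ away from $Z$ and use (5.3).

Define $\psi^\sharp=A+G\omega_n$ in $S_n$, and $w^\sharp=w[\psi^\sharp]$. The function $w^\sharp$ is holomorphic outside the cores. If $s_n^{\rm new}=s_n$, then $\psi^\sharp=\psi$ in $S_n$.

### 5.3. The force on a vortex

The field acting on the $j$-th core is
$$A_j(Z)=\psi^\sharp(Z)-\Gamma_j\,(\mathcal N\theta_j)\big((Z-Z_j)/\rho\big).$$
It is harmonic in $|Z-Z_j|<1/2$, and $|w[A_j]|\le C\log K$ there by (5.3) and (5.6). Hence
$$\alpha_j(\mathbf x)=\Gamma_j^{-1}\big(A_j(Z_j+\rho\mathbf x)-A_j(Z_j)\big)$$
is $O(\rho\log K)$ in $C^1(\{|\mathbf x|\le2\})$. Lemma 3.1 defines
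$$\theta_j^{\rm new}=\theta[\alpha_j]\in\Theta.\tag{5.7}$$

Write $\operatorname{Res}_jg=\frac1{2\pi i}\oint_{|Z-j|=1/4}g\,dZ$. Define the force and the moments
$$F_j=\operatorname{Res}_j(w^\sharp)^2,\qquad d_{k,j}=\operatorname{Res}_j\big[\big((Z-j)^k-\zeta_j^k\big)(w^\sharp)^2\big]\quad(k\ge1),\qquad m_j=d_{1,j}.$$

For a $J$-periodic sequence $f$ put $\hat f(\xi)=J^{-1}\sum_{j\bmod J}f_je^{-i\xi j}$, for $\xi\in L_n\mathbb Z\cap(-\pi,\pi]$. Let $M(D)$ denote the multiplier with symbol $M(\xi)$ on $[-\pi,\pi]$. The Fourier series of $\xi^2$ gives
$$(D^2\zeta)_j=2\sum_{l\ne j}(-1)^{l-j}\,\frac{\zeta_l-\zeta_j}{(l-j)^2}.\tag{5.8}$$

**Lemma 5.2.** *There is a function $\Lambda$, holomorphic in $|\operatorname{Im}X|<K/8$ with $|\Lambda|\le C\varepsilon\log K$, such that*
$$F_j=(D^2\zeta)_j+2(-1)^j\Lambda(j)+O(K^{-4}\varepsilon).$$
*Moreover, uniformly in $k\ge3$,*
$$m_j=1+2b_j+\frac{(-1)^js(j)}{\pi}+O(\varepsilon^2),\qquad d_{2,j}=2\zeta_j+O(K\varepsilon^2),\qquad d_{k,j}=O(K\varepsilon^2).$$

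*Proof.* On the circle $|Z-j|=1/4$ we have $w^\sharp=\Gamma_j/(Z-Z_j)+w[A_j]+O(\rho)$. Therefore, uniformly in $k\ge1$,
$$F_j=2\Gamma_j\,w[A_j](Z_j)+O(K\rho),\qquad d_{k,j}=k\zeta_j^{k-1}\Gamma_j^2+O(K\rho).$$
This proves the statements about the moments.

For the force, start from
$$w[A_j](Z_j)=w[A](Z_j)+\sum_{l\ne j}\Gamma_l\,\mathcal K(Z_j,Z_l)+\Gamma_jR(Z_j,Z_j)+O(\rho)$$
and expand at $\zeta=0$, using (5.3) and (5.6). The terms containing $b$ contribute $O(\|b\|\log K)$. The terms of second or higher order in $(\zeta,s,w[A])$ contribute $O(K\varepsilon^2)$. Both are $O(K^{-4}\varepsilon)$. Four terms remain.

1. The term of order zero is $(-1)^j\big(R_0(0)+\sum_{l\ne0}(-1)^l\mathcal K_0(l)\big)$. The bracket is the alternating sum over $\mathbb Z$ of the even part of $\mathcal K_0$, which has no pole at $0$. It is $O(e^{-cK})$ by (5.4).
2. The term linear in $\zeta$ that comes from $(Z-Z')^{-1}$ is $\sum_{l\ne j}(-1)^l(\zeta_l-\zeta_j)(l-j)^{-2}$. By (5.8) it equals $\frac12(-1)^j(D^2\zeta)_j$.
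3. Differentiating $R$ in its first argument gives $(-1)^j\zeta_j\sum_l(-1)^lR_0'(l)$. This is $O(e^{-cK})$ by (5.4).
4. The rest is $\Lambda(j)$, where
$$\Lambda(X)=w[A](X)+\frac1{2\pi}\Big(R_0(0)s(X)+\sum_{l\ne0}\mathcal K_0(l)s(X-l)\Big)+\sum_l(-1)^l\,(\zeta_l\cdot\nabla_{Z'})R(X,l).$$

The function $\Lambda$ is holomorphic in the stated strip. Its three parts are bounded by $C\varepsilon$, $C\varepsilon\log K$ and $C\|\zeta\|/K$. Multiplying by $2\Gamma_j=2(-1)^j+O(\varepsilon)$ finishes the proof. ∎

### 5.4. New strengths and positions

On $[-\pi,\pi]$ define
$$\tilde\chi(\xi)=\chi_0(K\xi),\qquad\chi(\xi)=\chi_0(6K\xi),\qquad M(\xi)=\frac{1-\chi(\xi)}{\xi^2}.$$
The operators $\tilde\chi(D)$ and $\chi(D)$ have norm at most $C$ on $\ell^\infty$, since their kernels are samples of rescaled Schwartz functions. By the multiplier bound, $\chi(D)D^k$ has norm at most $C$ uniformly in $k\ge1$, and $M(D)$ has norm at most $CK^3$. Set
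$$W=\sum_{k\ge2}\frac{\chi(D)(-iD)^{k-2}d_k}{k!}$$
and
$$b^{\rm new}=-\tfrac12\tilde\chi(D)\big[\operatorname{Re}m-1-2b\big],\qquad\zeta^{\rm new}=\zeta-W-M(D)F.\tag{5.9}$$

**Lemma 5.3.** *For large $K$, we have $\|b^{\rm new}\|\le K^{-5}\varepsilon$ and $\|\zeta^{\rm new}\|\le K^{1/2}\varepsilon$.*

*Proof.* The operator $\cos^2(D/2)$ sends $(-1)^jg(j)$ to $-\frac14(-1)^j$ times the second difference of $g$. So if $g$ is bounded and holomorphic in $|\operatorname{Im}X|<K/8$, Cauchy's estimates give
$$\big\|\cos^{2k}(D/2)\big[(-1)^jg(j)\big]\big\|\le CK^{-2k}\|g\|,\qquad k=2,3.\tag{5.10}$$

Factor $\tilde\chi=\tilde\chi\cdot\big(\chi_0(\xi)\cos^{-6}(\xi/2)\big)\cdot\cos^6(\xi/2)$. Lemma 5.2 and (5.10) with $g=s$ give
$$\|b^{\rm new}\|\le CK^{-6}\varepsilon+C\varepsilon^2\le K^{-5}\varepsilon .$$

Next, Lemma 5.2 gives
$$W=\chi(D)\zeta+O(K\varepsilon^2),\qquad M(D)F=(1-\chi(D))\zeta+2M(D)\big[(-1)^j\Lambda(j)\big]+O(\varepsilon/K).$$
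Decompose
$$M(\xi)=(1-\chi(\xi))\,\frac{1-\cos^4(\xi/2)}{\xi^2}+M(\xi)\cos^4(\xi/2).$$
The first multiplier has norm at most $C$. By (5.10), the second sends $(-1)^j\Lambda(j)$ to $O(\|\Lambda\|/K)$. Hence $\|\zeta^{\rm new}\|\le C\varepsilon\log K\le K^{1/2}\varepsilon$. ∎

## 6. Proof of Theorem 2

Fix $K$ large enough for the estimates above, all of which are uniform in $n$. Formulas (5.2), (5.5), (5.7) and (5.9) define a map of $\mathcal X$ into itself.

Each component of this map depends on the unknowns of finitely many rows. It is obtained from them by solving linear Dirichlet problems, taking contour integrals and uniformly convergent series, and applying Lemma 3.1. The map is therefore continuous in the product topology. By the Schauder–Tychonoff theorem it has a fixed point. We show that this fixed point gives the required flow.

**Step 1: the sheets cancel.** Since $s_n^{\rm new}=s_n$, equation (5.1) becomes $\Delta\psi=\sum_n\omega_n$, and $w^\sharp=w$ in each $S_n$. Each $\theta_j=\theta[\alpha_j]$ is smooth. So $\psi$ is smooth in the slab and $w$ is holomorphic outside the cores.

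**Step 2: each core is steady up to a uniform drift.** Work in row coordinates in the disc $|Z-j|\le1/4$, and put $\mathbf x=(Z-Z_j)/\rho$. Let $\beta_j$, $\Phi$ and $f_{\alpha_j}$ be given by Lemma 3.1. Then
$$\tilde\psi:=\psi+\Gamma_j\,\beta_j\cdot\mathbf x$$
equals $\Gamma_j\Phi$ plus a constant for $|\mathbf x|\le2$. Define
$$B_j=2\pi\Gamma_j^2\rho^{-2}\int_0^{\Phi}f_{\alpha_j}(t)\,dt\qquad(|\mathbf x|\le2).$$
This function vanishes for $|\mathbf x|\ge3/2$, so it extends smoothly by zero. It satisfies
$$\nabla B_j=\omega_n\nabla\tilde\psi.\tag{6.1}$$

Write $\tilde w=w[\tilde\psi]=w+\lambda_j$, where the constant $\lambda_j$ vanishes exactly when $\beta_j=0$. We have $\partial_{\bar Z}\tilde w=\omega_n/2$, and (6.1) gives $\partial_{\bar Z}(\tilde w^2)=2\partial_ZB_j$. Stokes' formula $\operatorname{Res}_jg=\frac1\pi\int\partial_{\bar Z}g$ and the moment conditions in $\Theta$ yield
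$$\operatorname{Res}_j\tilde w=\Gamma_j,\qquad\operatorname{Res}_j[(Z-Z_j)\tilde w]=0,$$
$$\operatorname{Res}_j\tilde w^2=0,\qquad\operatorname{Res}_j[(Z-Z_j)\tilde w^2]=-\frac2\pi\int B_j .$$
Substituting $w=\tilde w-\lambda_j$, we find
$$F_j=-2\Gamma_j\lambda_j,\qquad m_j\in\mathbb R.\tag{6.2}$$

**Step 3: the momentum flux is exact at low frequencies.** By (5.5), the equation $a_n^{\rm new}=a_n$ implies that $w^2-T_n$ has no frequencies $|\ell|\le1/h_n$ on the midline of gap $n$. That is,
$$\frac1{2\pi}\int_{y=y_n^*}w^2e^{-i\ell z}\,dz=2\,\widehat{\tau^\pm}(\ell)\,e^{\pm4\ell}\qquad(|\ell|\le1/h_n).\tag{6.3}$$
For $|\ell|\le1/(2h_n)$, the integrals for gaps $n-1$ and $n$ are therefore equal. When $n=0$, the only such integer is $\ell=0$, and equality is the hypothesis $\int\tau^+=\int\tau^-$.

Apply Cauchy's theorem between the two midlines. In the coordinates of row $n$ it gives
$$\sum_{j\bmod J}\operatorname{Res}_j\big[w^2e^{-i\xi Z}\big]=0\qquad\big(\xi\in L_n\mathbb Z,\ |\xi|\le1/(3K)\big).$$
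Expanding $e^{-i\xi Z}$ about $Z=j$, we obtain for these $\xi$
$$\sum_{k\ge0}\frac{(-i\xi)^k}{k!}\,\widehat{F\zeta^k}(\xi)-i\xi\,\hat m(\xi)-\xi^2\sum_{k\ge2}\frac{(-i\xi)^{k-2}}{k!}\,\widehat{d_k}(\xi)=0.\tag{6.4}$$
This range of $\xi$ covers the support of $\chi$.

**Step 4: the forces vanish.** Since $m$ is real and $b^{\rm new}=b$, we have
$$m-1=(1-\tilde\chi(D))(m-1-2b).$$
Hence $\xi\hat m(\xi)=0$ for $|\xi|\le1/K$. Multiplying (6.4) by $\chi$ now gives
$$\sum_{k\ge0}\frac{\chi(D)(-iD)^k(F\zeta^k)}{k!}=D^2W .$$
On the other hand, $\zeta^{\rm new}=\zeta$ says that $W=-M(D)F$, so $D^2W=-(1-\chi(D))F$. Combining the two identities,
$$F=-\sum_{k\ge1}\frac{\chi(D)(-iD)^k(F\zeta^k)}{k!}.$$
Thus $\|F\|\le C\|\zeta\|\,\|F\|\le\frac12\|F\|$, and so $F=0$.

By (6.2), every $\beta_j$ vanishes. Then (6.1) gives (2.1), with $B$ the sum of all the $B_j$ over all rows. Therefore
$$v=(-\psi_y,\psi_x),\qquad P=B-\tfrac12|v|^2$$
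is a smooth steady Euler flow in the slab.

**Step 5: bounds.** Consider the region between the two midlines adjacent to row $n$. Where $|Y|\ge K/4$, Lemmas 4.1 and 5.1 bound $w$. Where $|Y|\le K/4$, we have $w=w[A]+w[G\omega_n]$, which is bounded by (5.6) and (5.3). So $|v|\le C_K$ throughout the slab.

In row coordinates $\omega_n$ is bounded and Lipschitz, uniformly in $n$. Interior Schauder estimates and (6.1) then bound $\nabla v$, $B$ and $\nabla B$ in these coordinates. In the original coordinates this gives $|P|\le C_K$ and
$$|\nabla v|+|\nabla P|\le C_K/h_n\le C_K'/(4-|y|).$$

**Step 6: fluxes.** The midlines do not meet the cores, so $\frac12|v|^2+P=B=0$ on them.

By Lemmas 4.1(i) and 5.1, we have $\psi(x,y_n^*)=\bar Ux+\psi^\pm(x)+O(h_n)$. Since $v_2=\psi_x$ is bounded, it follows that $v_2(\cdot,y_n^*)\overset{*}{\rightharpoonup}U^\pm$.

Finally, fix $\ell$ and let $|n|$ be large. By (6.3), the $\ell$-th Fourier coefficient of $\frac12w^2(\cdot,y_n^*)$ is $\widehat{\tau^\pm}(\ell)\,e^{-\ell(y_n^*\mp4)}$, which tends to $\widehat{\tau^\pm}(\ell)$. Since $w$ is bounded, (2.2) gives $(v_2^2+P)+iv_1v_2\overset{*}{\rightharpoonup}\tau^\pm$. This proves Theorem 2. ∎
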